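\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\homeo}{\mathrm{Homeo}_0(\A)}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Int}{\operatorname{int}}

\title{Annular chaos without recurrence or dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Passeggi and Tal gave a finitely verifiable condition for rotational chaos of non-wandering homeomorphisms of the annulus. We prove that the condition is sufficient for every homeomorphism isotopic to the identity, with the same constants. We then establish the conjecture that an invariant circloid with a non-trivial rotation interval carries positive topological entropy: it always contains a rotational horseshoe, whether or not it is attracting.
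\end{abstract}

\maketitle

\section{Introduction}

Orbits of an annulus homeomorphism may turn at different speeds without producing chaos, as the integrable twist map shows. Chaos is expected when the different speeds cannot be kept apart. Since Birkhoff this has been studied in two regimes: instability regions for conservative maps, and attractors for dissipative ones.

In the first regime, Le Calvez and Tal \cite{LT1,LT2} showed that an instability region with two rotation numbers contains a topological horseshoe. In the second, Passeggi, Potrie and Sambarino \cite{PPS} found a rotational horseshoe in every attracting circloid with a non-trivial rotation interval. Theorem E of \cite{LT2} gives a horseshoe when the circloid is locally stable or the map is dissipative, and the remark following it asks whether either hypothesis is needed. That neither is needed is a folklore conjecture. A proof was announced in an earlier version of \cite{PT}, but the current version makes no such claim and lists the statement as a conjecture.

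Passeggi and Tal \cite{PT} turned both results into criteria that involve finitely many iterates, and these have led to computer-assisted proofs of chaos \cite{CGPT}. Their main theorem assumes that the map is non-wandering, and its dissipative counterpart assumes a trapping annulus. Passeggi and Pir\'an \cite{PP} removed the need for fixed points from the first criterion; see \cite{CLP} for an application. They still require the map to be non-wandering, or area-preserving with a condition on the ends.

Here we remove the global hypotheses from both criteria of \cite{PT}, and we prove the conjecture on circloids.

\subsection{Disjoint pairs of neighborhoods.}
Let $\A=\T^1\times\R$, and let $\homeo$ be the set of its homeomorphisms isotopic to the identity. If $F$ lifts $f\in\homeo$ to $\R^2$, a fixed point $x$ of $f$ has an integer \emph{rotation number} $k$, given by $F(\tilde x)=\tilde x+(k,0)$. The \emph{rotational difference} of two fixed points is the difference of these integers. A set $X$ \emph{visits} a set $Y$ if $f^n(X)\cap Y\neq\emptyset$ for some $n\ge0$.

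Following \cite{PT}, neighborhoods $U_0,U_1$ of fixed points $x_0,x_1$ form an \emph{$N$-disjoint pair of neighborhoods} ($N$-dpn) if
\[
\bigcup_{j=0}^N f^j(U_0)\qquad\text{and}\qquad\bigcup_{j=0}^N f^j(U_1)
\]
are disjoint and each lies in an open disk. We take $U_0,U_1$ path connected, which covers closed disks and connected open sets. The points are \emph{$N$-Birkhoff related} if there is an $N$-dpn whose members visit each other.

\subsection{Results.}
The first result is Theorem A of \cite{PT} without the non-wandering hypothesis.

\begin{thmA}
Let $f\in\homeo$ have fixed points $x_0,x_1$ with rotational difference $\rho\geq1$. If they are $N$-Birkhoff related and $N\rho\ge3$, then $f$ exhibits rotational chaos.
\end{thmA}

\begin{obs}
As pointed out in \cite{PT}, the conclusion fails for $N\rho\le2$ even among non-wandering maps. Theorem \ref{t.trees} below is a more flexible statement, in which the union of a set with its image may be essential.
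\end{obs}

The second result settles the conjecture.

\begin{thmB}
Let $\cC$ be a circloid invariant under $f\in\homeo$ whose rotation interval is not a point. Then some power of $f$ has a rotational horseshoe contained in $\cC$. In particular, $h_{\mathrm{top}}(f|_{\cC})>0$.
\end{thmB}

As a consequence, the trapping annulus in Theorem C of \cite{PT} can be dispensed with.

\begin{thmC}
Let $\mathcal K$ be an essential annular continuum invariant under $f\in\homeo$. Let $U_0,U_1$ be an $N$-dpn for fixed points with rotational difference $\rho$, where $N\rho\ge3$. If each $U_i$ meets both components of $\A\setminus\mathcal K$, then the unique circloid in $\mathcal K$ contains a rotational horseshoe for a power of $f$.
\end{thmC}

\begin{obs}
Theorem A needs fixed points and the results of \cite{PP} do not, so neither contains the other. We do not know whether the fixed points and the global hypothesis can be dropped simultaneously.
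\end{obs}

Several ingredients come from earlier work. Lemma \ref{l.exchange} is the forcing proposition of \cite{LT1}, restated for open sets. Proposition \ref{p.criterion} is a variant of the horseshoe construction of \cite{LT2}. Lemma \ref{l.drift} adapts the idea of \cite[Theorem 3.1]{PT} to sets that are only forward invariant. Invariant brick decompositions are due to Sauzet \cite{Sa} and Le Calvez \cite{LC2}. Arcs in the two complementary domains of a circloid were used as barriers in \cite{PPS}.

\subsection{Organization of the paper.}
Section \ref{s.prelim} states the results we quote. Section \ref{s.tracks} gives conditions for a horseshoe in terms of the ways orbits enter and leave a band. Theorem A is proved in Section \ref{s.A}, and Theorems B and C in Section \ref{s.B}.

\section{Topological and dynamical preliminaries}\label{s.prelim}

\subsection{Topological preliminaries}
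For $X\subset\R^2$ we write $X+k$ for $X+(k,0)$. A subset of $\A$ is \emph{inessential} if it lies in an open disk, and \emph{essential} otherwise. An \emph{essential annular continuum} is a continuum whose complement has exactly two components $\cU^+$ and $\cU^-$, which are neighborhoods of the two ends. A \emph{circloid} is a minimal such continuum. Its boundary lies in $\partial\cU^+\cap\partial\cU^-$; see \cite[Section 2]{PT}.

\begin{lemma}[{\cite[Lemma 4.1]{KP}}]\label{l.interval}
If $\tilde X,\tilde Y$ are lifts of inessential continua of $\A$, the integers $k$ for which $\tilde X$ meets $\tilde Y+k$ form an interval.
\end{lemma}

A \emph{half-plane} is the closure of one side of a properly embedded line in a plane. Pairwise disjoint proper rays, or half-planes, have a cyclic order at infinity. If $r_1,r_2,r_3,r_4$ are in this order, every path connected set containing $r_1\cup r_3$ meets every path connected set containing $r_2\cup r_4$. We call this fact \emph{interlacing}.

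A \emph{rectangle} is a closed disk with two disjoint boundary arcs, its \emph{sides}. A path \emph{crosses} the rectangle if it lies in it and joins the sides.

\begin{lemma}[\cite{PZ}]\label{l.stretch}
Let $Q$ be a planar rectangle, $K\subset Q$ a compact set, and $\varphi$ a continuous map from $K$ to the plane. If every path crossing $Q$ has a subpath in $K$ whose image crosses $Q$, then $\varphi$ has a fixed point in $K$.
\end{lemma}

\subsection{Dynamical preliminaries}

\subsubsection{Rotation sets and horseshoes.}
The rotation set of a compact invariant set $X$ consists of the limits of $\mathrm{pr}_1(F^{n_i}(z_i)-z_i)/n_i$, where $n_i\to\infty$ and the $z_i$ lift points of $X$. For a continuum it is an interval.

As in \cite{PT}, a \emph{rotational horseshoe} is a compact invariant set with three properties: its rotation set is not a point; it is semiconjugate to a full shift on at least two symbols; and the fiber over each periodic sequence contains a periodic point of the same minimal period. A map \emph{exhibits rotational chaos} if some power has a rotational horseshoe.

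\begin{thm}[{\cite[Theorem G]{KP}}]\label{t.realize}
If the rotation interval of an invariant circloid is not a point, each rational number in it is the rotation number of a periodic point in the boundary of the circloid.
\end{thm}

\subsubsection{Maximal isotopies and foliations.}\label{ss.fol}
Let $G$ lift $g\in\homeo$. By \cite{BCL} there is a maximal isotopy from the identity to $g$ whose lift to $\R^2$ ends at $G$. The points fixed by the isotopy lift to fixed points of $G$. Let $S$ be a component of their complement, $P$ its universal cover, and $\Pi$ the deck group. Maximality means that the isotopy lifts to one ending at a fixed point free homeomorphism $h$ of the plane $P$, which commutes with $\Pi$.

The inclusion $S\subset\A$ gives a homomorphism $\deg:\Pi\to\Z$ and a map $p:P\to\R^2$ such that
\[
p\circ h=G\circ p,\qquad p\circ\eta=p+\deg\eta\quad(\eta\in\Pi).
\]

By \cite{LC2}, $P$ has a $\Pi$-invariant oriented foliation such that every $z$ is joined to $h(z)$ by a transverse path, that is, one crossing the leaves from right to left. A transverse path meets each leaf at most once.

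Let $\Gamma$ be a closed transverse loop in $S$. The \emph{band} of a lift of $\Gamma$ is the union of the leaves it meets. Each component of the complement of the band is a half-plane bounded by a leaf, and lies on one side of the lift. We use the following alternative.
\begin{itemize}
\item If $\Gamma$ has a transverse self-intersection in the sense of \cite{LT1}, two other lifts of $\Gamma$ pass across the band, from one side to the other, in opposite directions.
\item Otherwise, since $S$ is planar, \cite[Proposition 2]{LT1} gives a simple transverse loop with the same bands as $\Gamma$, and the leaves meeting it form an open annulus.
\end{itemize}

\subsubsection{Brick decompositions.}
Call $X\subset P$ \emph{free} if $h(X)\cap X=\emptyset$, an \emph{attractor} if $h(X)\subset X$, and a \emph{repeller} if $h^{-1}(X)\subset X$.

Fix a locally finite tiling of $P$ by free closed disks, dual to a triangulation. Any union of tiles is a subsurface, so a connected one has connected interior. A \emph{decomposition} is a partition of the tiles into classes whose unions, the \emph{bricks}, are connected and free. It is \emph{maximal} if no union of two adjacent bricks is free. By Zorn's lemma, every decomposition has a maximal coarsening.

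A \emph{chain} is a sequence of bricks $\beta_0,\dots,\beta_n$ with $h(\beta_i)\cap\beta_{i+1}\ne\emptyset$. The \emph{future} of a brick is the union of the bricks reached from it by chains with $n\ge0$, and the \emph{strict future} uses $n\ge1$. Pasts are defined symmetrically. A \emph{brick attractor} is a union of bricks containing the future of each of them; $h$ maps it into its interior. The remaining bricks form a \emph{brick repeller}.

\begin{thm}[\cite{Fr,LR,Sa,LC1}; see {\cite[Section 2]{Xa}}]\label{t.bricks}
No chain with $n\ge1$ is closed. In a maximal decomposition, the future, strict future, past and strict past of each brick are connected. In particular, the components of a brick attractor, or repeller, are again brick attractors, or repellers.
\end{thm}

\section{Results on entries and exits}\label{s.tracks}

We keep the notation of \ref{ss.fol} and fix $\sigma\in\Pi$ with $\deg\sigma\neq0$. In this section ``translate'' refers to powers of $\sigma$, and ``visits'' refers to $h$.

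We say that \emph{$G$ has slow horseshoes} if for every $\varepsilon>0$ some power $g^n$ has a rotational horseshoe that contains two fixed points of $g^n$ with different rotation numbers, and whose rotation set for $G^n$ lies in $(-n\varepsilon,n\varepsilon)$.

\subsection{A horseshoe criterion}

\begin{lemma}\label{l.exchange}
Let $R,R'$ be repellers and $L,L'$ attractors, all open, connected and pairwise disjoint. Assume that they contain rays in the cyclic order $R,R',L,L'$. If $R$ visits $L$ and $R'$ visits $L'$, then $R$ visits $L'$ and $R'$ visits $L$.
\end{lemma}
\begin{proof}
For suitable $n,m\ge0$ the sets $h^n(R)\cup L$ and $R'\cup h^{-m}(L')$ are connected, so they meet by interlacing. The set $h^n(R)$ misses $R'$, and $L$ misses both $R'$ and $h^{-m}(L')$. Hence $h^n(R)$ meets $h^{-m}(L')$. The other claim is symmetric.
\end{proof}

\begin{prop}\label{p.criterion}
Let $A,B$ be half-planes with $h^{-1}(A)\subset\Int A$ and $h(B)\subset\Int B$. Assume that all their translates are pairwise disjoint, locally finite, and ordered as $\dots,B,A,\sigma B,\sigma A,\dots$. If $A$ visits $\sigma^4B$, then $G$ has slow horseshoes.
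\end{prop}
\begin{proof}
Write $A_k=\sigma^kA$ and $B_k=\sigma^kB$. For any large $n$ there is an arc $\alpha\subset\Int h^n(A)$ from $A$ to $B_4$ that meets these sets only at its endpoints. The sets $h^n(A_k)\supset A_k$ are pairwise disjoint, so $\alpha$ misses $\sigma^k\alpha$ and $A_k$ for $k\neq0$.

The arc $\alpha$ meets $B_2$ and $B_3$. Indeed, for $j\in\{2,3\}$ stop $\alpha$ at its first point in $\bigcup_{k\geq j}B_k$. Call the subarc $\alpha_j$, and say it ends in $B_k$. If $k>j$, the set $A\cup\alpha_j\cup B_k$ is disjoint from its image under $\sigma^{-1}$. This contradicts interlacing for $A_{-1},A,B_{k-1},B_k$.

So $\sigma\alpha$ meets $B_4$; let $\alpha'$ be its part up to the first point in $B_4$. Let $\Omega$ be the half-plane bounded by $\alpha$, $\alpha'$, an arc $e_4\subset\partial B_4$ and half-lines of $\partial A$ and $\partial A_1$, which contains all of $B_1$ outside a compact set. It misses every $\Int A_k$.

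For $j=2,3$, the far part of $B_j$ lies beyond $\alpha'$, and $B_j$ meets $\alpha$. Therefore $B_j$ contains a crosscut $e_j$ of $\Omega$ from $\alpha'$ to $\alpha$. Let $Q_j\subset\Omega$ be the rectangle with sides $e_j$ and $e_{j+1}$, and put $Q'_j=\sigma^{-j}Q_j$.

Let $\omega$ cross $Q'_j$. It joins $B_1$ to $B$ and misses every $\Int A_k$. So $h^n(\omega)$ joins $h^n(B_1)$ to $h^n(B)$ and misses $\partial\Omega\setminus e_4$. The sets $h^n(B_1)\subset B_1$ and $h^n(B)\subset B$ are connected, unbounded, and disjoint from $\partial\Omega\cup e_2\cup e_3$. Thus the first lies in the unbounded component of $\Omega\setminus(e_2\cup e_3)$, and the second lies outside $\Omega$. The path $h^n(\omega)$ must leave $\Omega$ through $e_4$, so it has subpaths crossing $Q_2$ and $Q_3$.

Fix $m\ge 1$ and let $\varphi_i=(\sigma^{-i}h^n)^m$ for $i=2,3$. We have shown that every path crossing $Q'_j$ has a subpath whose image under $\varphi_i$ crosses $Q'_i$. By compactness, for each $(i_k)\in\{2,3\}^\Z$ there are points $z_k\in Q'_{i_k}$ with $z_k=\varphi_{i_k}(z_{k-1})$. By Lemma \ref{l.stretch}, they can be chosen with the same period as $(i_k)$ when this sequence is periodic.

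The projections of all such points $z_0$ form a compact set $\Lambda\subset\A$ invariant under $g^{nm}$. Let $D$ be the diameter of $p(Q'_2\cup Q'_3)$. The horizontal displacement of $G^{nm}$ at $p(z_0)$ is within $D$ of $m\,i_1\deg\sigma$. For $m>2D$, the symbol $i_1$ is therefore a continuous function on $\Lambda$, and $\Lambda$ is a rotational horseshoe. Its rotation numbers for $G^{nm}$ lie between $2m\deg\sigma$ and $3m\deg\sigma$, and both values are attained at fixed points. Since $n$ is arbitrarily large, we are done.
\end{proof}

\subsection{Tracks}
Let $\hat x\in P$ satisfy $h(\hat x)=\sigma^v\hat x$ with $v\ge1$. A \emph{track} consists of open repellers $\cP_k=\sigma^k\cP_0$ and open attractors $\cQ_k=\sigma^k\cQ_0$, $k\in\Z$, such that
\[
\cP_k\subset\cP_{k+1},\qquad \cQ_{k+1}\subset\cQ_k,\qquad \cP_k\cap\cQ_{k+1}=\emptyset,
\]
and such that $\cP=\bigcup\cP_k$ and $\cQ=\bigcup\cQ_k$ are connected and contain $\hat x$.

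Choose paths $\delta^-\subset\cP$ and $\delta^+\subset\cQ$ from $\hat x$ to $\sigma\hat x$. The translates $\sigma^{-k}\delta^-$ with $k$ large form the \emph{left ray}, and the $\sigma^{k}\delta^+$ with $k$ large form the \emph{right ray}. For $K\ge1$, let $R_K$ be the component of $\cP_{-K}$ containing a tail of the left ray. Let $L_K$ be the component of $\cQ_K$ containing a tail of the right ray. These two sets are disjoint. Following the orbit of $\hat x$, one sees that $R_K$ is a repeller, $L_K$ is an attractor, and $R_K$ visits $L_K$.

An \emph{exit} is a half-plane $B$ with $h(B)\subset\Int B$ that meets $\cQ$ and misses $\cP$. We also require that it is either $\sigma$-invariant or has pairwise disjoint, locally finite translates. \emph{Entries} are defined by exchanging $h$ with $h^{-1}$ and $\cP$ with $\cQ$. Whenever several entries and exits are considered together, any two of their translates are assumed equal or disjoint.

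An entry or exit projects to a closed non-compact subset of the annulus $P/\sigma$ that misses an essential loop. So it accumulates on exactly one end of that annulus, which we call its \emph{side}. If it is $\sigma$-invariant, it projects onto a neighborhood of that end.

An exit is \emph{active} if every $R_K$ visits it, and an entry is \emph{active} if it visits every $L_K$. Translates of active entries and exits are active.

\begin{lemma}\label{l.confined}
Let $A$ be an entry and $B$ an exit on the same side. Then neither is $\sigma$-invariant, and $R_K\cap A=L_K\cap B=\emptyset$ for all large $K$.
\end{lemma}
\begin{proof}
The first claim holds because $A$ and $B$ are disjoint. Choose coordinates on $P/\sigma$ in which each of them contains a vertical ray going to the lower end. The left ray, the translates of $A$ and $B$ in alternation, and the right ray are then in their evident cyclic order.

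Take a translate $B'$ of $B$ to the left of $A$. Consider a proper path that comes up from the lower end in $B'$, continues along a compact path in $\cQ$, and ends along the right ray. It separates $A$ from a tail of the left ray. It lies in $B'\cup\cQ_k$ for some $k$, so it misses $R_K$ for large $K$. Hence $R_K\cap A=\emptyset$. The claim for $L_K$ is symmetric.
\end{proof}

\begin{prop}\label{p.active}
Let $A$ be an entry and $B$ an active exit on the same side. If $A$ is active, or visits an exit $Z$ on the other side, then $G$ has slow horseshoes.
\end{prop}
\begin{proof}
Translate $A$ so that it lies between $B$ and $\sigma B$, and take $K$ large. Let $L'=L_K$ in the first case and $L'=\Int Z$ in the second. By Lemma \ref{l.confined}, the sets $R_K,\Int A,\Int\sigma^4B,L'$ are pairwise disjoint, and they are in this cyclic order. Lemma \ref{l.exchange} shows that $A$ visits $\sigma^4B$, so Proposition \ref{p.criterion} applies.
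\end{proof}

\begin{cor}\label{c.crossing}
If on each side there is an entry that visits an exit on the other side, then $G$ has slow horseshoes.
\end{cor}
\begin{proof}
Let $A'$ visit $B$ and let $A$ visit $B'$, where $A$ and $B$ are on the same side. By Lemma \ref{l.confined}, for large $K$ we can apply Lemma \ref{l.exchange} to $R_K,\Int A',L_K,\Int B$. So $B$ is active, and Proposition \ref{p.active} applies with $Z=B'$.
\end{proof}

The next lemma is the source of the constant in Theorem A.

\begin{lemma}\label{l.drift}
Assume $v\ge2$. Let $\gamma\subset\cP\cap\cQ$ be an arc starting at $\hat x$ and disjoint from its other translates. Suppose that $h(\gamma)$ misses $\sigma\gamma$ and $\sigma^{2v-1}\gamma$. Then every exit visited by $\gamma$, and every entry visiting $\gamma$, is active unless it is $\sigma$-invariant.
\end{lemma}
\begin{proof}
By symmetry we treat an exit $B$, and we write $B_k=\sigma^kB$. For large $n$, the arc $h^n(\gamma)$ starts at $\sigma^{nv}\hat x$, outside every $B_k$, and meets $B$. Let $\alpha_n$ be its part up to the first point in $\bigcup B_k$, and say that this point is in $B_{k_n}$.

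We claim that $k_{n+1}>k_n$. Otherwise $j=k_{n+1}-v$ satisfies
\[
j+1-v<j<k_n+1-v<k_n.
\]
The connected set $X=\alpha_n\cup\sigma^{-v}\alpha_{n+1}$ joins $B_j$ to $B_{k_n}$ and meets no other translate of $B$. By interlacing, $X$ meets $\sigma^{1-v}X$. Each of the two arcs is disjoint from its own translates, which leaves two possibilities:
\begin{itemize}
\item $\sigma^{-v}\alpha_{n+1}$ meets $\sigma^{1-v}\alpha_n$, so $h(\gamma)$ meets $\sigma\gamma$;
\item $\alpha_n$ meets $\sigma^{1-2v}\alpha_{n+1}$, so $h(\gamma)$ meets $\sigma^{2v-1}\gamma$.
\end{itemize}
Both are excluded, and the claim follows.

Thus $\sigma^{-k}\gamma$ visits $B$ for arbitrarily large $k$. For each $K$, these arcs lie in $R_K$ once $k$ is large.
\end{proof}

\section{Proof of Theorem A}\label{s.A}

Theorem A will be deduced from the following statement. By a tree we mean a finite topological tree.

\begin{thm}\label{t.trees}
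Let $G_0$ lift $g\in\homeo$, and let $d\ge0$ be an integer. Let $Y_0,Y_1\subset\A$ be disjoint trees containing fixed points $x_0,x_1$ with rotation numbers $k_0,k_1$. Assume that $k_1-k_0\ge2d+3$ and that, for $i=0,1$,
\begin{equation}\label{e.dev}
G_0(\tilde Y_i)\cap(\tilde Y_i+k)=\emptyset\quad\text{whenever }|k-k_i|>d .
\end{equation}
If $Y_0$ and $Y_1$ visit each other, then $G=G_0-(k_0+d+1)$ has slow horseshoes.
\end{thm}

Suppose for a contradiction that $G$ has no slow horseshoes. For $G$, the rotation number of $x_0$ is $-(d+1)$, and that of $x_1$ is some $v\ge d+2$. By \eqref{e.dev}, each $\tilde Y_i$ is disjoint from its image under $G$. So the trees avoid the points fixed by a maximal isotopy. Because they visit each other, they lie in the same component $S$. Their lifts to $P$ are free.

Give $S$ a complete hyperbolic metric without cusps. A \emph{marker} is a lift $y\in P$ of $x_0$ or $x_1$. It satisfies $h(y)=\tau_yy$ for some $\tau_y\in\Pi$ of non-zero degree. The \emph{axis} of $y$, and of the lifted tree containing $y$, is the oriented axis of $\tau_y$. The orbit of $y$ tends to the two endpoints of this axis. Fix a marker $\hat x$ over $x_1$, with axis $\tilde c$ and lifted tree $\hat Y$.

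\subsection{The axes}

\begin{lemma}\label{l.simple}
The axes project to simple closed geodesics $c_0,c_1$, which are equal or disjoint. Moreover, $h(\hat x)=\sigma^v\hat x$, where $\sigma$ has degree $1$ and generates the stabilizer of $\tilde c$.
\end{lemma}
\begin{proof}
Let $y$ be a marker and $\phi$ its leaf. A transverse path from $y$ to $\tau_yy$ projects to a closed transverse loop. Let $\cP_k$ be the set of points from which a transverse path goes to $\tau_y^k\phi$. Let $\cQ_k$ be the set of points reached by a transverse path from $\tau_y^k\phi$. These sets form a track for $\tau_y$.

A complementary half-plane of the band that is entered by a transverse path from the band is an exit. Only local finiteness needs checking. If its translates were disjoint but accumulated at some point, two of their boundary leaves would cross a common transverse arc, and the two half-planes would be nested. Likewise, a complementary half-plane from which a transverse path enters the band is an entry. By Corollary \ref{c.crossing}, the trajectories of markers cannot pass across the band in both directions.

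By the alternative in \ref{ss.fol}, the loop of $x_i$ has the same bands as a simple loop $\Gamma_i$, and so is homotopic to a multiple of it. Hence $\Gamma_i$ has degree $\pm1$, and the claim about $\sigma$ follows.

Consider the annulus formed by the leaves meeting $\Gamma_1$. If $\Gamma_0$ met both sides of its complement, lifts of $\Gamma_0$ would pass across the band in both directions. So $\Gamma_0$ misses one side, and is disjoint from some simple core curve of that annulus. Disjoint simple loops have equal or disjoint simple geodesic representatives.
\end{proof}

Two disjoint oriented geodesics, going from $a$ to $b$ and from $a'$ to $b'$, are \emph{parallel} if the cyclic order of the endpoints is $a,b,b',a'$ up to reversal. Otherwise they are \emph{opposite}.

When $c_0\ne c_1$, these geodesics cut $S$ into three parts. They have degrees of opposite sign, so the middle part lies on the right of both or on the left of both. Consequently, \emph{two axes that no other axis separates are opposite}. We call the side of $c_1$ facing $c_0$ \emph{inner} and the other side \emph{outer}, and we use the same words for its lifts.

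\subsection{Invariant decompositions}
Choose a $\Pi$-invariant tiling with the markers interior to tiles. Take it so fine that the tiles meeting any given lifted tree have a free union, and that these unions are pairwise disjoint. Let $\cD_0$ be the decomposition whose bricks are these unions and the remaining tiles. We speak of chains between points or lifted trees, meaning chains between their bricks.

For $\eta\in\Pi\setminus\{1\}$, an \emph{$\eta$-decomposition} is an $\eta$-invariant decomposition in which no brick is fixed by a non-trivial power of $\eta$. It is \emph{adapted} if each component of an $\eta$-invariant brick attractor, or repeller, is a brick attractor, or repeller.

\begin{lemma}\label{l.adapted}
Every $\eta$-decomposition has an adapted coarsening. In an adapted $\eta$-decomposition, let $y$ be a marker with $h(y)=\eta^ly$ and $l\ge1$. Then the union of the futures of the points $\eta^ky$, $k\in\Z$, is connected, and so is the union of their pasts.
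\end{lemma}
\begin{proof}
By Zorn's lemma, take a coarsening $\cD$ that is maximal among $\eta$-decompositions. Two adjacent bricks in different $\eta$-orbits have a non-free union, since otherwise they could be merged equivariantly.

Let $\cD'$ be a maximal coarsening of $\cD$, with no invariance required. By the previous remark, each brick of $\cD'$ is a union of $\eta$-translates of a single brick of $\cD$. So an $\eta$-invariant brick attractor of $\cD$ is a brick attractor of $\cD'$. The same holds for repellers, and Theorem \ref{t.bricks} shows that $\cD$ is adapted.

In the union of the futures, the component containing $y$ is an attractor, so it contains $\eta^ly$ and is $\eta^l$-invariant. An $\eta^l$-invariant path meets its image under $\eta$, as one sees by comparing highest and lowest points in $P/\eta$. So this component is $\eta$-invariant, and it is the whole union. Pasts are treated in the same way.
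\end{proof}

Fix an adapted $\sigma$-decomposition $\cD$ coarser than $\cD_0$. Let $\cP_k$ be the interior of the union of the pasts of $\sigma^j\hat x$ for $j\le k$. Let $\cQ_k$ be the interior of the union of the futures of $\sigma^j\hat x$ for $j\ge k$.

A brick common to $\cP_k$ and $\cQ_{k+1}$ would give a chain from $\hat x$ to $\sigma^{-j}\hat x$ for some $j>0$. Combining translates of it with the step from $\hat x$ to $\sigma^v\hat x$ would produce a closed chain. So these sets form a track, by Lemma \ref{l.adapted}, and $\hat Y\subset\cP\cap\cQ$.

The following lemma replaces the non-wandering hypothesis.

\begin{lemma}\label{l.key}
Assume $c_0\neq c_1$. A marker whose axis is not $\tilde c$ does not belong to $\cP\cap\cQ$.
\end{lemma}
\begin{proof}
Suppose that $y$ is such a marker and $y\in\cP\cap\cQ$. There are chains from a translate $w^-$ of $\hat x$ to $y$, and from $y$ to a translate $w^+$ of $\hat x$. Let $\tilde c$ go from $a$ to $b$, and let the axis of $y$ go from $a'$ to $b'$. We first build one decomposition in which the future of $y$ contains rays to $b$ and $b'$, and its past contains rays to $a$ and $a'$.

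Put $\tau=\sigma^v$ and pass to an adapted $\tau$-decomposition coarser than $\cD$. By Lemma \ref{l.adapted}, there is a path from $w^+$ to $\tau w^+$ each of whose tiles is reached by a chain from some $\tau^kw^+$. There is also a path from $w^-$ to $\tau w^-$ each of whose tiles is joined by a chain to some $\tau^kw^-$.

Together with the two chains through $y$, these are finitely many chains. They remain chains when each brick involved is replaced by a suitable compact connected union of its tiles, and this can be done $\tau$-equivariantly. We obtain a $\tau$-invariant family $\mathcal F$ of compact connected free unions of tiles, with no tiles in common and finite modulo $\tau$, that carries all these chains and both paths.

Apply the same construction to an adapted $\tau_y$-decomposition. It gives two paths from $y$ to $\tau_yy$, one for futures and one for pasts, and a $\tau_y$-invariant family $\mathcal F'$ carrying the corresponding chains.

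The two families stay at bounded distance from the respective axes, which have no common endpoint. So all but finitely many members of $\mathcal F'$ are disjoint from the members of $\mathcal F$. Take a maximal decomposition in which each of these members, and each member of $\mathcal F$, lies in a brick. Let $X^+$ and $X^-$ be the strict future and the strict past of $y$ in it. By Theorem \ref{t.bricks} they are connected and have disjoint interiors.

The set $X^+$ contains $\tau^kw^+$ and $\tau_y^ky$ for all large $k$. Hence its interior contains the far translates of the two paths chosen for futures. So $\Int X^+$ contains a line $\ell^+$ joining $b$ to $b'$. Likewise, $\Int X^-$ contains a line $\ell^-$ joining $a$ to $a'$. These lines are disjoint, so the two axes are parallel.

The first axis met on the way from $\tilde c$ to the axis of $y$ therefore separates the two and is opposite to $\tilde c$. Let $u$ be a marker with this axis. Its orbit goes from the boundary arc between $b$ and $b'$ to the boundary arc between $a'$ and $a$. For large $n$, the line $\ell^+$ separates $h^{-n}(u)$ from $h^n(u)$, and the line $\ell^-$ separates $h^n(u)$ from $\ell^+$.

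The past of $h^n(u)$ is connected and contains $h^{-n}(u)$. So it meets $\ell^+$, and it follows that $h^n(u)\in X^+$. This is impossible, because $X^+$ is connected, contains $\ell^+$ and misses $\ell^-$.
\end{proof}

\subsection{Proof of Theorem \ref{t.trees}}
A component of the complement of a connected unbounded subsurface of $P$ has connected boundary. So its closure is a half-plane whenever it is unbounded. Non-empty brick attractors and repellers are unbounded, since there is no closed chain. It follows that the components of $P\setminus\cP$ are half-planes and brick attractors. As in Lemma \ref{l.adapted}, each is $\sigma$-invariant or has pairwise disjoint translates.

\medskip\noindent\emph{Case 1: $c_0\ne c_1$.}
The components of $P\setminus\cP$ that meet $\cQ$ are exits. Their union with $\overline\cQ$ is a connected $\sigma$-invariant brick attractor. Those components of the complementary brick repeller that meet $\cP$ are entries. Every brick that is in $\cQ$ but not in $\cP$ lies in an exit, and every brick that is in $\cP$ but not in $\cQ$ lies in an entry.

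Exits and entries may touch along their boundaries. When applying Section \ref{s.tracks}, we replace each exit by its image under $h$, which does not affect visits or sides. If an entry or exit contains a marker, its side is the side of $\tilde c$ on which the axis of that marker lies.

The tree $\hat Y$ visits a lift $\hat Y'$ of $Y_0$ and is visited by a lift $\hat Y''$ of $Y_0$. By Lemma \ref{l.key}, $\hat Y'$ lies in an exit $B$, and $\hat Y''$ lies in an entry $A$. Since $v-1>d$, condition \eqref{e.dev} shows that $h(\hat Y)$ misses $\sigma\hat Y$ and $\sigma^{2v-1}\hat Y$. So Lemma \ref{l.drift} applies to the arcs in $\hat Y$ that start at $\hat x$.

If $A$ and $B$ are both inner, neither is $\sigma$-invariant, so both are active. Proposition \ref{p.active} gives a contradiction.

Suppose that $B$ is outer. The outer part of $S$ is bounded by $c_1$ alone. So a geodesic from $\tilde c$ to the axis of $\hat Y'$ crosses another lift $\eta^{-1}\tilde c$ of $c_1$ from its outer side to its inner side. Then $\eta\hat Y$ visits $\eta\hat Y'$, and their axes lie on the outer and inner sides of $\tilde c$ respectively.

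Consider the union of the futures of the translates of $\eta\hat Y$. Its component containing $\eta\hat Y$ is a brick attractor, so it contains the forward orbits of both markers. Thus it meets the $\sigma$-invariant path $\bigcup_k\sigma^k\delta^-\subset\cP$, and hence $\eta\hat Y\subset\cP$. Symmetrically, $\eta\hat Y'\subset\cQ$.

By Lemma \ref{l.key}, $\eta\hat Y$ lies in an outer entry and $\eta\hat Y'$ lies in an inner exit, so the former visits the latter. The exit $B$ is on the same side as this entry. It is therefore not $\sigma$-invariant, and so it is active. Again Proposition \ref{p.active} gives a contradiction.

If $A$ is outer, apply the same argument to $h^{-1}$ and $\sigma^{-1}$.

\medskip\noindent\emph{Case 2: $c_0=c_1$.}
Let $y$ be a marker over $x_0$ with axis $\tilde c$, so that $h(y)=\sigma^{-(d+1)}y$. If $y$ were in $\cP\cap\cQ$, there would also be a chain from $y$ to $\sigma^ky$ for some $k>0$, and hence a closed chain. After reversing time if necessary, we may assume $y\notin\cP$.

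The component $B$ of $P\setminus\cP$ containing $y$ also contains $\sigma^{-(d+1)}y$. So it is a $\sigma$-invariant half-plane, whose boundary is at bounded distance from $\tilde c$.

Attach to each axis $\ell=\eta\tilde c$ the attractor $B_\ell=\eta B$, and call the corresponding side of $\ell$ positive. As $B_\ell$ is a union of bricks of $\cD_0$, it contains every lifted tree visited by a lifted tree it contains. Among the lifted trees with axis $\ell$, it contains those over $Y_0$ and not those over $Y_1$. It contains a lifted tree with another axis exactly when that axis is on the positive side of $\ell$; to see this, follow the orbit of the marker in both directions.

Let a lift $\hat Y_0$ of $Y_0$, with axis $\ell_0$, visit a lift $\hat Y_1$ of $Y_1$, with axis $\ell_1$. Then $\hat Y_1\subset B_{\ell_0}$, so $\ell_1$ is on the positive side of $\ell_0$. Since $B_{\ell_1}$ does not contain $\hat Y_1$, it does not contain $\hat Y_0$, so $\ell_0$ is on the negative side of $\ell_1$.

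Because $c_1$ separates $S$, the first axis $\ell$ met on the way from $\ell_0$ to $\ell_1$ has $\ell_0$ on its positive side. So $\ell\ne\ell_1$, and $\ell_1$ is on the negative side of $\ell$. Then $B_\ell$ contains $\hat Y_0$ but not $\hat Y_1$, a contradiction. \qed

\subsection{Proof of Theorem A}
After decreasing $N$, we may assume that $N=1$ and $\rho\ge3$, or that $(N,\rho)$ is $(2,2)$ or $(3,1)$. Let $U_0,U_1$ be the given $N$-dpn. We first show that they visit each other under $f^N$.

There is nothing to prove if $N=1$. Otherwise put $e=2/\rho\le N$, and let $F$ be the lift of $f$ fixing the lifts of $x_0$. Take arcs $\gamma_i\subset U_i$ starting at $x_i$ such that $\gamma_1$ visits $\gamma_0$. Let $m$ be the first time this happens, so that $m>N$. Shorten the arcs until $f^m(\gamma_1)\cap\gamma_0$ consists only of the common endpoint of these two arcs. Choose lifts such that $F^m(\tilde\gamma_1)$ meets $\tilde\gamma_0$.

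The sets
\[
X_0=\tilde\gamma_0\cup F^{-e}(\tilde\gamma_0),\qquad X_1=F^{m-e}(\tilde\gamma_1)\cup\bigl(F^m(\tilde\gamma_1)-2\bigr)
\]
are lifts of inessential continua, and $X_1$ meets both $X_0$ and $X_0-2$. By Lemma \ref{l.interval}, it meets $X_0-1$. There is no contact at time $m-e$ and only one at time $m$. So the only possibility is that $F^{m+e}(\tilde\gamma_1)$ meets $\tilde\gamma_0+1$.

This new contact is not between the two endpoints, since then $F^e(\tilde\gamma_0)$ would meet $\tilde\gamma_0+1$. We can therefore shorten the arcs again, keeping the contact at time $m+e$ and losing the one at time $m$.

If $N=2$, one of $m$ and $m+1$ is even. If $N=3$ and $m\not\equiv2\pmod 3$, one of $m$ and $m+2$ is a multiple of $3$. If $m\equiv2\pmod 3$, the shortened arcs have first contact at time $m+1$ or $m+2$, and we are in the previous situation. So $U_1$ visits $U_0$ under $f^N$, and the reverse visit is treated in the same way.

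Now let $Y_i\subset U_i$ be a tree containing $x_i$ and the two points of $U_i$ involved in these visits. The sets $Y_i\cup f^N(Y_i)$ are inessential. So Theorem \ref{t.trees} applies to $g=f^N$ with $d=0$ and $k_1-k_0=N\rho\geq3$. \qed

\section{Proofs of Theorems B and C}\label{s.B}

Let $F$ lift $f$, and let $\cU^\pm$ be the components of $\A\setminus\cC$. Denote by $\rho^\pm$ the prime-end rotation numbers of $F$ on their two sides of $\cC$; see \cite[Section 2]{PT}. To place the horseshoe inside $\cC$, we first simplify the dynamics outside it.

\begin{lemma}\label{l.modify}
For each $q\ge1$ there is $g\in\homeo$, with a lift $G_0$, such that:
\begin{itemize}
\item $G_0=F^q$ over a neighborhood of $\cC$;
\item $g$ is the identity outside a compact set;
\item every periodic orbit of $g$ in $\cU^\pm$ has rotation number within $6$ of $q\rho^\pm$.
\end{itemize}
\end{lemma}
\begin{proof}
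Identify $\cU^+$ with $\T^1\times(0,1)$, so that $\T^1\times\{1\}$ is the circle of prime ends. This preserves the rotation numbers of periodic orbits. Let $s$ be an integer nearest to $q\rho^+$. On a collar $\R\times[1-\delta,1]$, the map induced by $F^q-s$ has horizontal displacement less than $2$.

Let $J$ be the image of $\T^1\times\{1-\delta\}$. We prolong the image of $\{0\}\times[1-\delta,1]$ by an arc below $J$. The arc follows $J$ closely, for at most one turn, to a lowest point of $J$. It then descends to a point $(0,\delta')$ with $\delta'$ small. Its lift can be kept in $[-4,4]\times(0,1]$.

By the Schoenflies theorem, the map on the collar extends to a homeomorphism that sends $\{0\}\times[\delta',1-\delta]$ to this arc and is the identity below height $\delta'$. Its horizontal displacement is at most $5$. Do the same in $\cU^-$.
\end{proof}

\begin{proof}[Proof of Theorem B]
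Choose $M$ so that every coloring of the pairs of an $M$-element set with four colors has a monochromatic subset of size four. By Theorem \ref{t.realize}, there are periodic points $y_1,\dots,y_M\in\partial\cC$ whose rotation numbers are distinct and different from $\rho^\pm$. Choose a large common multiple $q$ of their periods. We may assume that their rotation numbers $k_i$ for $F^q$ differ from each other, and from $q\rho^\pm$, by more than $20$.

Let $g$ and $G_0$ be given by Lemma \ref{l.modify}. Fix a compact annulus $\A_0=\T^1\times[-H,H]$ whose interior contains $\cC$ and the support of $g$.

\medskip\noindent\emph{Step 1: an arc at each periodic point.}
Take pairwise disjoint arcs in $\Int\A_0$ from the points $y_i$ to the region near the bottom where $g$ is the identity. Choose each of them to begin by passing through points of both $\cU^+$ and $\cU^-$ very close to $y_i$. The lift of such an arc has a $G_0$-image that meets its translate by some $k\neq k_i$, because this happens at the far endpoint.

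Let $\lambda_i$ be the shortest initial subarc with this property. It still meets $\cU^+$ and $\cU^-$. The sets
\[
E_i^+=\lambda_i\cup g(\lambda_i),\qquad E_i^-=\lambda_i\cup g^{-1}(\lambda_i)
\]
are essential, compact and path connected.

By minimality, any intersection of $G_0(\tilde\lambda_i)$ with $\tilde\lambda_i+k$, for $k\ne k_i$, involves the far endpoint of one of the two arcs. So there are at most two such $k$. By Lemma \ref{l.interval}, the arc $\lambda_i$ satisfies \eqref{e.dev} with $d=2$.

Suppose that two of these arcs visit each other. Theorem \ref{t.trees} then gives a rotational horseshoe for a power of $g$, whose periodic orbits have $G_0$-rotation numbers within $4$ of some $k_i$. By Lemma \ref{l.modify}, these orbits lie in $\cC$. The closure of their union is again a rotational horseshoe. It is contained in $\cC$, where $g=f^q$, so the theorem follows.

It remains to rule out the possibility that, in every pair, one arc fails to visit the other.

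\medskip\noindent\emph{Step 2: four ordered arcs.}
If $\lambda_i$ does not visit $\lambda_j$, the sets $g^n(E_i^+)$ are disjoint from the sets $g^{-m}(E_j^-)$ for $n,m\ge0$. The former all contain $y_i$ and the latter all contain $y_j$. So the former lie either all above or all below the latter.

Color each pair by the direction of a missing visit and by this position. By the choice of $M$, after relabeling and possibly exchanging the ends of $\A$, we obtain four arcs such that
\begin{equation}\label{e.above}
g^n(E_i^+)\ \text{lies above}\ g^{-m}(E_j^-)\qquad\text{for }1\le i<j\le4,\quad n,m\ge0 .
\end{equation}

An \emph{ascent along} an essential compact set $E$ is a path that runs in $E$, and then in the upper component of $\A_0\setminus E$ to the top boundary. \emph{Descents} are defined symmetrically. If $E$ lies above $E'$, ascents along $E$ are disjoint from descents along $E'$. Choose the following paths in $\A_0$:
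\begin{itemize}
\item an ascent $\zeta^+$ along $E_1^+$ from a point $u^-\in\lambda_1\cap\cU^-$;
\item a descent $\zeta^-$ along $E_4^-$ from a point $u^+\in\lambda_4\cap\cU^+$;
\item a path $\xi^-\subset\cU^-$ from the bottom endpoint of $\zeta^-$ to $u^-$;
\item a path $\xi^+\subset\cU^+$ from the top boundary to $u^+$;
\item for $i=2,3$, an ascent $\theta_i^+$ along $E_i^+$ and a descent $\theta_i^-$ along $E_i^-$, both starting at $y_i$.
\end{itemize}
By \eqref{e.above}, for $n\ge0$ and $i=2,3$,
\begin{equation}\label{e.avoid}
g^n(\zeta^+)\cap\theta_i^-=\emptyset,\qquad g^{-n}(\zeta^-)\cap\theta_i^+=\emptyset .
\end{equation}

\medskip\noindent\emph{Step 3: winding numbers.}
We work in the strip $\Sigma=\R\times[-H,H]$. For a path $\Lambda$ with endpoints on $\partial\Sigma$, let $w(\Lambda,z)$ be its algebraic intersection number with a path from $z\notin\Lambda$ to the right end of $\Sigma$. This number is locally constant in $z$, additive in $\Lambda$, and invariant under $G_0$. We choose the sign so that it equals $1$ far to the left of a path going from bottom to top. Below, $K$ is a large constant that does not depend on $n$, and $i\in\{2,3\}$.

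Let $\Lambda=\tilde\xi^-\cdot\tilde\zeta^+$ be a lift of $\xi^-\cdot\zeta^+$. Then
\begin{equation}\label{e.w1}
w(\Lambda,\tilde y_i+k)=1\ \text{ for }k\le-K,\qquad w(\Lambda,\tilde y_i+k)=0\ \text{ for }k\ge K .
\end{equation}

Fix $n\ge1$. The path $g^n(\xi^-)$ starts on $\zeta^-$. Let $t$ be the last parameter at which it meets $\zeta^-$, and say that $G_0^n(\tilde\xi^-(t))$ lies on $\tilde\zeta^-+j$.

Since $\cU^-$ is invariant, $g^n(\xi^-)$ misses $\xi^+$. So after time $t$ it misses the path $\xi^+\cdot\zeta^-$, which joins the two boundary circles. The part of $G_0^n(\tilde\xi^-)$ after time $t$ therefore stays within a horizontal distance of $j$ that is bounded independently of $n$.

Define $\Lambda_n$ to be the path that climbs $\tilde\zeta^-+j$ from the bottom to $G_0^n(\tilde\xi^-(t))$, follows the rest of $G_0^n(\tilde\xi^-)$, and finishes along $G_0^n(\tilde\zeta^+)$. For $|k-j|\ge K$, the lift of $\theta_i^-$ starting at $\tilde y_i+k$ misses the first two pieces. It misses the third by \eqref{e.avoid}. The third piece also misses the bottom of $\Sigma$, so we can go on along the bottom to one of the ends of $\Sigma$. This gives
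\begin{equation}\label{e.w2}
w(\Lambda_n,\tilde y_i+k)=1\ \text{ for }k\le j-K,\qquad w(\Lambda_n,\tilde y_i+k)=0\ \text{ for }k\ge j+K .
\end{equation}

The difference $\Lambda-G_0^{-n}(\Lambda_n)$ is a path with both endpoints on the bottom. It consists of a part of $\tilde\xi^-$ and a part of $G_0^{-n}(\tilde\zeta^-+j)$, and it misses the top. For $|k|\ge K$, the lift of $\theta_i^+$ starting at $\tilde y_i+k$ misses the first part. It misses the second by \eqref{e.avoid}. So $w$ vanishes for this difference at $\tilde y_i+k$, and
\[
w(\Lambda_n,\tilde y_i+k+nk_i)=w(\Lambda,\tilde y_i+k)\qquad\text{for }|k|\ge K .
\]
Comparing with \eqref{e.w1} and \eqref{e.w2}, we get $|j-nk_i|<2K$ for both $i=2$ and $i=3$. Hence $n|k_2-k_3|<4K$ for every $n$, which contradicts $k_2\neq k_3$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Under exactly these hypotheses, Theorem 5.1 of \cite{PT} states that $\mathcal K$ contains a unique circloid, and that its rotation set contains an interval of length $\rho-2/N>0$. This circloid is invariant, so Theorem B applies.
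\end{proof}

\end{document}
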